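\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{claim}{Claim}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Full rigidity for zero sets of random Taylor series\\ in the unit disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

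\begin{document}
\maketitle

\begin{abstract}
We study random Taylor series in the unit disk whose coefficients are independent and identically distributed, up to deterministic weights of polynomial size. For the Gaussian series of Peres and Vir\'ag, the zeros outside a compact set do not even determine how many zeros lie inside it.

We show that this behavior is exceptional. Assuming only that the series converges, its zero set is fully rigid unless the coefficients are complex Gaussian or a multiple of a real Gaussian, and in these two cases number rigidity fails. For non-Gaussian coefficients with a finite moment of some positive order, the zeros in an arbitrarily small neighborhood of one boundary point already determine the series, up to a monomial factor. This applies, for instance, to the series $\sum\pm z^n$.
\end{abstract}

\section{Introduction}

The zeros of a random analytic function can be so strongly dependent that some of them carry exact information about the others. We study this phenomenon for the series
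\begin{equation}\label{eq:f}
f(z)=\sum_{n\ge0}\xi_na_nz^n,
\end{equation}
where the $a_n$ are positive numbers and the $\xi_n$ are independent copies of a complex random variable $\xi$.

Suppose first that $\xi$ is a standard complex Gaussian and $f$ is entire. Ghosh and Peres \cite{GP} discovered that, for $a_n=(n!)^{-1/2}$, the zeros outside a disk determine the number and the sum of the zeros inside it. Ghosh and Krishnapur \cite{GK} found weights for which any prescribed finite number of power sums is determined. Kiro and Nishry \cite{KN} then produced, within this natural class, zero sets that are \emph{fully rigid}: the outside zeros determine the inside zeros completely. Their functions have infinite order of growth. All these results rest on variance bounds for linear statistics. For fully (or maximally) rigid processes of other kinds, see \cite{GL,KL,LR,Bj}.

In the unit disk $\D$ the known results point the other way. For $a_n=1$ and standard complex Gaussian $\xi$, Peres and Vir\'ag \cite{PV} showed that the zeros form the determinantal process with the Bergman kernel. Holroyd and Soo \cite{HS} proved that this process is insertion and deletion tolerant, so it is not even number rigid. Its conditional measures were computed by Bufetov \cite{Bu}. Moreover, Ledoan, Merkli and Starr \cite{LMS} showed that the same process is the local limit of the zeros near the unit circle $\T$ whenever $\E\xi=\E\xi^2=0$ and $\E|\xi|^2=1$.

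One might therefore expect the absence of rigidity to be universal. We prove the opposite: \emph{every} non-Gaussian law gives a fully rigid zero set. Thus full rigidity needs no rapid growth, and it is present in the classical series of Littlewood and Steinhaus. To our knowledge, even number rigidity was not known for these series.

\subsection{Weights and coefficient laws}

Throughout the paper the weights satisfy, for some $\gamma>-\frac12$,
\begin{equation}\label{eq:weights}
a_n\asymp(n+1)^\gamma,\qquad \sum_{n\ge0}\Big(1-\frac{a_n}{a_{n+1}}\Big)^2<\infty .
\end{equation}
This covers $a_n=1$ and the whole hyperbolic family (see Section \ref{sec:ex}).

A \emph{coefficient law} is the law of a non-constant complex random variable $\xi$ with $\E\log^+|\xi|<\infty$. The series \eqref{eq:f} then has radius of convergence $1$ almost surely (a.s.). If the logarithmic moment is infinite, the radius is $0$. We call $\xi$ \emph{Gaussian} if $(\re\xi,\im\xi)$ is a Gaussian vector, possibly degenerate, with any mean. A Gaussian law is \emph{exceptional} if
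\begin{enumerate}
\item $\xi-\E\xi$ is rotation invariant, or
\item $\xi$ is a constant complex multiple of a real random variable.
\end{enumerate}

\subsection{Rigidity of the zeros in the disk}

We write $\cZ_f$ for the zeros of $f$ in $\D\setminus\{0\}$, counted with multiplicity.

\begin{defn}
The process $\cZ_f$ is \emph{determined by} a set $U$ if $\cZ_f=\Gamma(\cZ_f\cap U)$ a.s., for some measurable map $\Gamma$. It is \emph{fully rigid} if it is determined by $\D\setminus K$ for every compact $K\subset\D$. It is \emph{number rigid} if, for every such $K$, the number $\#(\cZ_f\cap K)$ is a.s.\ equal to a measurable function of $\cZ_f\setminus K$.
\end{defn}

Our first result decides the question of rigidity for all coefficient laws.

\begin{thm}\label{thm:1}
If the coefficient law is not exceptional, then $\cZ_f$ is fully rigid. If it is exceptional, then $\cZ_f$ is not number rigid.
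\end{thm}

In particular, there are no intermediate levels of rigidity in this class. The second result shows that far fewer zeros suffice. It also compares different laws, so we introduce a second series with the same weights,
\[
g(z)=\sum_{n\ge0}\eta_na_nz^n .
\]

\begin{thm}\label{thm:2}
Let $\mu$ and $\nu$ be coefficient laws with a finite moment of some positive order, and suppose that $\mu$ is not Gaussian. There are Borel sets of sequences $\Omega_\mu$ and $\Omega_\nu$, of full measure for the respective product laws, with the following property. If $(\xi_n)\in\Omega_\mu$, $(\eta_n)\in\Omega_\nu$, and $\cZ_f\cap U=\cZ_g\cap U$ for some open set $U\subset\C$ that meets $\T$, then
\[
g(z)=\lambda z^kf(z)\qquad\text{for some }\lambda\in\C\setminus\{0\},\ k\in\Z .
\]
In particular, for coefficients with law $\mu$, the process $\cZ_f$ is determined by every open set that meets $\T$.
\end{thm}

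\begin{cor}\label{cor}
Let $\xi$ and $\eta$ have laws $\mu$ and $\nu$ as in Theorem \ref{thm:2}, and suppose that $\nu$ is not the law of a constant multiple of $\xi$. Then, for every open set $U$ that meets $\T$, the laws of $\cZ_f\cap U$ and $\cZ_g\cap U$ are mutually singular.
\end{cor}

\begin{rem}
The origin has to be left out of $\cZ_f$: if $a_n=1$ and $\PP[\xi=0]>0$, the order of vanishing of $f$ at $0$ is random and independent of the other zeros. If $\PP[\xi=0]=0$, nothing is left out.
\end{rem}

\begin{rem}
We do not know whether the moment assumption in Theorem \ref{thm:2} can be removed, as it is in Theorem \ref{thm:1}.
\end{rem}

\begin{rem}
The proof has two parts. First we show that if $f$ and $g$ have the same zeros near an arc, then $g/f$ continues analytically across the arc and has constant modulus on it. This is a local, distribution-free relative of \cite[Theorem 6]{PV}, where the modulus of a Gaussian series is recovered from \emph{all} its zeros. It requires integrability estimates for $\log|f|$. For such estimates under stronger assumptions on $\xi$, see \cite{NNS,Ya,MY}.

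Multiplication by $g/f$ is then a linear filter that turns one independent sequence into another. In the second part we show that this filter is a multiple of a shift. The principle that a non-Gaussian input identifies the phase of a filter comes from time series analysis; see Lii and Rosenblatt \cite{LiR} and Cheng \cite{Ch}. We need a version in which the variance may be infinite, only a short arc of frequencies is visible, and the filter depends on the sequences themselves. Its last step, by finite differences and Marcinkiewicz's theorem, follows the classical proof of the Darmois--Skitovich theorem \cite{KLR}.
\end{rem}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}

Let $\xi$ and $\eta$ have coefficient laws $\mu$ and $\nu$. We consider two cases.
\begin{description}
\item[Case I.] Both laws have a finite moment of some order $\alpha\in(0,2]$.
\item[Case II.] $\mu=\nu$, and $\E|\xi|^\alpha=\infty$ for every $\alpha>0$.
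\end{description}
Each almost sure statement below concerns only one of the two sequences. We state it for $f$, and it applies to $g$ as well. We take $\Omega_\mu$ and $\Omega_\nu$ to be Borel sets of full measure on which all these statements hold, with $\Omega_\mu=\Omega_\nu$ if $\mu=\nu$. To begin with, a.s.\ $f\not\equiv0$ and $|\xi_n|\le e^{o(n)}$, and in Case I also $|\xi_n|=O(n^{1/\alpha})$, by the Borel--Cantelli lemma.

The positive constants $C,c$ may depend on the weights and the laws. Norms and integrals on $\T$ refer to normalized Lebesgue measure, and we identify $\T$ with $\R/2\pi\Z$ when convenient. For a large real number $N$ put
\begin{equation}\label{eq:v}
v_n=N^{-\gamma}a_ne^{-n/N}\asymp W\Big(\frac{n+1}N\Big),\qquad W(x)=x^\gamma e^{-x}.
\end{equation}
Sections \ref{sec:radii}--\ref{sec:fourier} deal with Case I, and Section \ref{sec:heavy} with Case II.

\subsection{Choice of the radii}\label{sec:radii}

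The function
\[
q(x)=\E\frac{|\xi|^2}{x^2+|\xi|^2},\qquad x>0,
\]
is continuous and strictly decreasing, $x^2q(x)$ is increasing, and $q(x)\le Cx^{-\alpha}$. For $N\ge1/q(1)$ define $S=S_\mu(N)\ge1$ by $Nq(S)=1$. Then
\begin{equation}\label{eq:S}
c\sqrt N\le S\le CN^{1/\alpha}.
\end{equation}
The tail of $\xi$ may be irregular, so we select scales at which $q$ behaves well, in the spirit of P\'olya peaks.

\begin{claim}\label{cl:scales}
There are $\kappa\in(0,1]$ and a sequence of values $N\to\infty$ along which, for both laws,
\begin{equation}\label{eq:good}
Nq(x)\ge c\,(S/x)^\kappa\quad(1\le x\le S),\qquad Nq(x)\le(S/x)^\kappa\quad(x\ge S).
\end{equation}
\end{claim}

\begin{proof}
Fix a large $N_0$ and put $s(t)=\log S_\mu(N_0e^t)+\log S_\nu(N_0e^t)$ for $t\ge0$. Both summands are nonnegative and increasing, and $s(t)\le C(1+t)$. Let $T\ge1$. Apply the Hardy--Littlewood weak type inequality to the measure $\mathrm{d}s$ on $[0,3T]$, whose mass is $O(T)$. We obtain $t\in[T,2T]$ with
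\[
|s(t')-s(t)|\le A|t'-t|,\qquad 0\le t'\le3T,
\]
where $A\ge1$ does not depend on $T$. After increasing $A$, this holds for $t'>3T$ too, since then $t'\le3(t'-t)$. By monotonicity each summand of $s$ obeys the same bound.

Put $N=N_0e^t$ and $\kappa=1/A$. Given $x\ge S_\mu(N_0)$, choose $t'$ so that $N_0e^{t'}=1/q(x)$. The bound becomes $\kappa|\log(x/S)|\le|\log(Nq(x))|$, which gives \eqref{eq:good} with $c=1$. The range $1\le x\le S_\mu(N_0)$ follows from the monotonicity of $q$, with a smaller $c$. The same applies to $\nu$.
\end{proof}

Until the end of Section \ref{sec:fourier}, $N$ runs through this sequence, and
\[
F(\theta)=\frac{f(e^{i\theta-1/N})}{SN^\gamma}=\frac1S\sum_{n\ge0}v_n\xi_ne^{in\theta}.
\]

\subsection{Preliminary claims}

For $M\ge2$ let $I_M$ be the set of integers in $[N/M,MN]$, and put
\[
\zeta_n=\frac{\xi_n}S\,\one\{|\xi_n|\le M^{2/\kappa}S\},\qquad F_M(\theta)=\sum_{n\in I_M}v_n\zeta_ne^{in\theta}.
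\]
With a constant $C_M$ independent of $N$, we have
\begin{equation}\label{eq:zeta}
|\zeta_n|\le C_M,\qquad \E|\zeta_n|^2\le C_Mq(S)=C_M/N,\qquad v_n\le C_M\quad(n\in I_M).
\end{equation}

\begin{claim}\label{cl:trunc}
We have $\lim_{M\to\infty}\limsup_{N}\E\min(1,\|F-F_M\|_2^2)=0$. Moreover, $\|F\|_2$ is bounded in probability.
\end{claim}

\begin{proof}
By \eqref{eq:good}, the probability that $|\xi_n|>M^{2/\kappa}S$ for some $n\in I_M$ is at most $2MNq(M^{2/\kappa}S)\le2/M$. For $v>0$,
\[
\E\min(1,v^2|\xi|^2/S^2)\le2q(S/v)\le\frac2N(v^\kappa+v^2).
\]
Here we used \eqref{eq:good} for $v\le1$ and the monotonicity of $x^2q(x)$ for $v\ge1$. By Parseval's identity and \eqref{eq:v}, the upper limit in the claim is at most
\[
\frac2M+C\int_{(0,\infty)\setminus[1/M,M]}(W^\kappa+W^2)\dd x .
\]
This tends to $0$ because $\gamma>-\frac12$. The second assertion follows, since $\E\|F_M\|_2^2$ is bounded for fixed $M$.
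\end{proof}

Next we bound $|F|$ from below. We start with a rough estimate, which comes from the Hamming bound for codes.

\begin{claim}\label{cl:rough}
With probability tending to $1$, $\|\log|F|\|_4\le C\log N$.
\end{claim}

\begin{proof}
The function $F$ is holomorphic for $\im\theta>-1/N$. Fix $\theta_0\in\R$ and put $h(w)=SF(\theta_0+w/N)$. We first show that, uniformly in $\theta_0$,
\begin{equation}\label{eq:small}
\PP\Big[\max_{|w|\le1/8}|h(w)|<N^{-4}\Big]\le CN^{-2}.
\end{equation}
Generate each $\xi_n$ by choosing with a fair coin between two independent copies $\xi_n',\xi_n''$ of $\xi$. Take $\delta>0$ with $\PP[|\xi_n'-\xi_n''|\ge\delta]\ge\delta$, and let
\[
\Lambda=\{n\in[N,2N]:|\xi_n'-\xi_n''|\ge\delta\}.
\]
Then $\#\Lambda\ge\delta N/2$ outside an event of probability $e^{-cN}$. Condition on all the pairs and on the coins outside $\Lambda$. Call a configuration of the coins in $\Lambda$ \emph{bad} if the event in \eqref{eq:small} occurs.

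If two configurations differ in $s$ places, where $1\le s\le4$, then the corresponding functions $h$ differ by
\[
D(w)=\sum_{j=1}^sd_je^{i\lambda_jw},\qquad |d_j|\ge c,\quad\lambda_j\in[1,2],\quad|\lambda_j-\lambda_l|\ge1/N\ \ (j\ne l).
\]
Apply $\prod_{j=2}^s(\frac{\mathrm d}{\mathrm dw}-i\lambda_j)$ to $D$ at $w=0$. Cauchy's estimates give $\max_{|w|\le1/8}|D|\ge cN^{-3}$. So, for large $N$, distinct bad configurations differ in at least five places, and the Hamming balls of radius $2$ around them are disjoint. The proportion of bad configurations is therefore at most $\binom{\#\Lambda}2^{-1}$. This proves \eqref{eq:small}.

Cover $[0,2\pi]$ by $O(N)$ intervals $|\theta-\theta_0|\le1/(8N)$. By \eqref{eq:small} and the polynomial growth of $\xi_n$, with probability tending to $1$ all the corresponding functions $h$ satisfy
\[
\max_{|w|\le1/8}|h|\ge N^{-4},\qquad\max_{|w|\le1/2}|h|\le N^C .
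\]
By Jensen's formula such a function has $O(\log N)$ zeros $w_j$ in $|w|\le1/4$. Factoring them out and using Harnack's inequality, we get $\log|h(w)|=\sum_j\log|w-w_j|+O(\log N)$ for $|w|\le1/8$. Hence $\log|h|$ has norm $O(\log N)$ in $L^4[-\frac18,\frac18]$. It remains to sum over the intervals and to use \eqref{eq:S}.
\end{proof}

\begin{claim}\label{cl:log}
$\|\log|F|\|_2$ is bounded in probability.
\end{claim}

\begin{proof}
Claim \ref{cl:trunc} takes care of $\log^+|F|\le|F|$. For the negative part we use Esseen's inequality \cite{Es}: if $X_n$ are independent real random variables, with independent copies $X_n'$, then for $x>0$,
\[
\sup_b\PP\Big[\Big|\sum_nX_n-b\Big|\le x\Big]\le C\Big(\sum_n\E\min\big(1,|X_n-X_n'|^2/x^2\big)\Big)^{-1/2}.
\]
It holds for complex variables too, by passing to the real or the imaginary parts, whichever gives the larger sum.

Let $\xi'$ be an independent copy of $\xi$, and choose $A$ with $\PP[|\xi'|\le A]\ge\frac12$. For $x\ge1$,
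\[
\tfrac12x^2q(x)\le\tfrac12\E\min(x^2,|\xi|^2)\le2\E\min(x^2,|\xi-\xi'|^2)+2A^2\le C\,\E\min(x^2,|\xi-\xi'|^2).
\]
The last step uses that $\xi$ is not constant. Apply Esseen's inequality to the terms of $SF$ with $N\le n\le2N$, for which $v_n\ge c$. Together with \eqref{eq:good} it gives, for all real $\theta$,
\[
\PP[|F(\theta)|\le t]\le C\big(Nq(tS)\big)^{-1/2}\le Ct^{\kappa/2},\qquad1/S\le t\le1 .
\]
Let $E=\{\theta:|F(\theta)|\le1/S\}$. The integral of $(\log^-|F|)^2$ over $\T\setminus E$ thus has bounded expectation, and the measure of $E$ satisfies $\E|E|\le CN^{-\kappa/4}$. The integral over $E$ is at most $|E|^{1/2}\|\log|F|\|_4^2$, which tends to $0$ in probability by Claim \ref{cl:rough}.
\end{proof}

\subsection{The Fourier coefficients of $\log|f|$}\label{sec:fourier}

\begin{claim}\label{cl:flat}
In Case I there are non-random radii $r_j\uparrow1$, the same for $f$ and $g$, such that a.s.
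\begin{equation}\label{eq:flat}
\int_\T\log|f(r_je^{i\theta})|\,\chi'(\theta)\dd\theta\to0\qquad\text{for all }\chi\in C^\infty(\T).
\end{equation}
\end{claim}

\begin{proof}
Fix an integer $k\ne0$. We first show that, for $\Phi\in C_c^\infty(\C)$,
\begin{equation}\label{eq:Phi}
\E\Big|\int_\T\Phi(F(\theta))e^{ik\theta}\dd\theta\Big|\to0 .
\end{equation}
Fix $M$ and $w\in\C$, and let $G=F_M-\E F_M$. By independence,
\[
\E e^{i\re[w(G(\theta)-G(\theta'))]}=\prod_{n\in I_M}\big(1+p_n(n\theta,n\theta')\big),
\]
where
\[
p_n(s,s')=\E\exp\big(i\re[wv_n(e^{is}-e^{is'})(\zeta_n-\E\zeta_n)]\big)-1 .
\]
By \eqref{eq:zeta} and the centering, $p_n$ and its derivatives up to order $4$ are $O(1/N)$, uniformly in $n\in I_M$. So the product equals $\exp(\sum_np_n(n\theta,n\theta'))+O(1/N)$, and the Fourier coefficient of $p_n$ of index $l\in\Z^2$ is $O(N^{-1}(1+|l|)^{-4})$. For fixed $l\ne0$ the functions $e^{in(l_1\theta+l_2\theta')}$, $n\in I_M$, are orthonormal. Summing over $l$, we find that $\sum_np_n(n\theta,n\theta')$ is within $O(N^{-1/2})$ of its mean in $L^2(\T^2)$. This sum is bounded, so the product is also within $O(N^{-1/2})$ of a constant. Integrating against $e^{ik(\theta-\theta')}$ gives
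\[
\E\Big|\int_\T e^{i\re[wG(\theta)]}e^{ik\theta}\dd\theta\Big|^2\to0 .
\]
By Fourier inversion and dominated convergence, \eqref{eq:Phi} holds with $G$ in place of $F$.

We have $|\E\zeta_n|^2\le C_M/N$, and $v_n-v_{n-1}\to0$ uniformly on $I_M$ because $a_{n+1}/a_n\to1$. Hence $\|(1-e^{i\theta})\E F_M\|_2\to0$, so $\E F_M\to0$ in measure. As $\Phi$ is bounded and Lipschitz, we may replace $G$ by $F_M$. Letting $M\to\infty$ and using Claim \ref{cl:trunc}, we obtain \eqref{eq:Phi}.

Given $A>0$, choose a smooth function $\Phi$, constant near $0$ and near $\infty$, with $|\Phi(w)|\le|\log|w||$ everywhere and $\Phi(w)=\log|w|$ when $|\log|w||\le A$. It differs from a compactly supported function by a constant, so \eqref{eq:Phi} applies. Also,
\[
\|\log|F|-\Phi(F)\|_1\le\frac2A\|\log|F|\|_2^2 .
\]
By Claim \ref{cl:log}, the coefficient
\[
X_k=\int_\T\log|F(\theta)|\,e^{ik\theta}\dd\theta=\int_\T\log|f(e^{i\theta-1/N})|\,e^{ik\theta}\dd\theta
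\]
tends to $0$ in probability, and $\sup_{k\ne0}|X_k|$ is bounded in probability. Thus $\sum_{k\ne0}k^{-2}|X_k|\to0$ in probability. Along a subsequence this holds a.s., for both laws, and \eqref{eq:flat} follows.
\end{proof}

\subsection{Very heavy tails}\label{sec:heavy}

In Case II a single term dominates the series on suitable circles. For a related effect in random polynomials, see \cite{KZ}.

\begin{claim}\label{cl:heavy}
In Case II there are non-random radii $r_j\uparrow1$ such that a.s.\ the oscillation of $\log|f|$ on the circle $|z|=r_j$ tends to $0$. In particular, \eqref{eq:flat} holds.
\end{claim}

\begin{proof}
Put $q_0(R)=\E\log^+(|\xi|/R)$ and $q_1(R)=\E\min(1,|\xi|/R)$. Both are positive and tend to $0$, and
\[
q_0(R)+q_1(R)=\int_R^\infty q_1(x)\frac{\mathrm dx}x .
\]
Suppose that $q_1\ge\alpha(q_0+q_1)$ for some $\alpha>0$ and all large $R$. The identity then gives $\PP[|\xi|>R]\le q_0(R)+q_1(R)=O(R^{-\alpha})$, which is excluded in Case II. So $q_1/q_0\to0$ along a sequence $R\to\infty$. Along it, put $N=q_0^{-2/3}q_1^{-1/3}$. Then
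\[
N\to\infty,\qquad Nq_0\to\infty,\qquad N^2q_0q_1\to0 .
\]

By \eqref{eq:v}, $\sum v_n\le CN$, and each interval $[s,2s]$ contains at most $CN$ of the numbers $v_n$. Also $ce^{-2n/N}\le v_n\le Ce^{-n/(2N)}$ for $n\ge N$. Therefore, for all $t>0$,
\begin{gather}
\sum_ntv_n\one\{tv_n\le1\}\le CN\min(1,t),\label{eq:h1}\\
cN\log^+t-CN\min(1,t)\le\#\{n:tv_n>1\}\le CN\big(\log^+t+\min(1,t)\big).\label{eq:h2}
\end{gather}
Let $Y_n=v_n|\xi_n|$, and let $n_*$ be the first index at which $Y_n$ is maximal. By \eqref{eq:h2} with $t=|\xi|/R$, we have $\sum_n\PP[Y_n>R]\asymp Nq_0\to\infty$. So $Y_{n_*}>R$ with probability tending to $1$. By independence and \eqref{eq:h1},
\begin{align*}
\E\Big[\one\{Y_{n_*}>R\}\sum_{n\ne n_*}\frac{Y_n}{Y_{n_*}}\Big]
&\le\sum_l\PP[Y_l>R]\cdot\sup_{y>R}\sum_n\E\Big[\frac{Y_n}y\one\{Y_n\le y\}\Big]\\
&\le CN^2q_0q_1\to0 .
\end{align*}
Thus $|f|/(N^\gamma Y_{n_*})\to1$ uniformly on $|z|=e^{-1/N}$, in probability. We pass to an a.s.\ convergent subsequence.
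\end{proof}

\subsection{Continuation of the quotient}\label{sec:cont}

We now fix $(\xi_n)\in\Omega_\mu$ and $(\eta_n)\in\Omega_\nu$, and assume that $f$ and $g$ have the same zeros in a region
\[
\{e^{i\theta-y}:\theta\in J,\ 0<y<y_0\}.
\]
In Case I, $J$ is an open arc or the whole circle. In Case II, $J$ is the whole circle. The function $H=g/f$ is meromorphic in $\D$ and has no zeros or poles in this region.

\begin{claim}\label{cl:cont}
$H$ continues holomorphically across $J$, and $|H|$ is equal to a positive constant $\rho$ on $J$.
\end{claim}

\begin{proof}
The function $u(\theta,y)=\log|H(e^{i\theta-y})|$ is harmonic on $J\times(0,y_0)$. We check that it is integrable there. In Case I, $\log^+|f(z)|=O(\log\frac2{1-|z|})$ and the circular means of $\log|f|$ increase. So $\log|f|$, and likewise $\log|g|$, belongs to $L^1(\D)$. In Case II, the circular means of $u$ are affine in $y$. By Claim \ref{cl:heavy}, $u$ is uniformly bounded on the circles $|z|=r_j$ with $j$ large, so it is bounded near $\T$ by the maximum principle.

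Let $\phi\in C_c^\infty(J\times(-y_0,y_0))$ be odd in $y$, and put $y_j=-\log r_j$. For large $j$, Green's formula gives
\[
\iint_{y>y_j}u(\theta,y)\,(\Delta\partial_\theta\phi)(\theta,y-y_j)\dd\theta\dd y=-\int_Ju(\theta,y_j)\,\partial_\theta\partial_y\phi(\theta,0)\dd\theta .
\]
The right side tends to $0$, by \eqref{eq:flat} for $f$ and for $g$. So the odd extension $\tilde u$ of $u$ satisfies $\iint\tilde u\,\Delta\partial_\theta\phi=0$. For even $\phi$ this holds by symmetry. By Weyl's lemma, $\partial_\theta\tilde u$ is harmonic on $J\times(-y_0,y_0)$. Being odd, it vanishes at $y=0$.

Since $\partial_\theta u=-\im(zH'/H)$, the reflection principle continues $zH'/H$ across $J$. Hence $H$ continues without zeros, and $\partial_\theta\log|H|=0$ on $J$.
\end{proof}

\subsection{Identifying the quotient}

Let $\cA$ be the algebra of smooth functions on $\T$ in Case I, and of real analytic functions in Case II. For $\chi\in\cA$ put $\widehat\chi(k)=\int_\T\chi(\theta)e^{ik\theta}\dd\theta$. These coefficients decay faster than any power in Case I, and exponentially in Case II. Write
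\[
\varphi_\mu(t)=\E e^{i\re(t\xi)},\qquad\psi_\mu(t)=\log|\varphi_\mu(t)|,\qquad t\in\C .
\]
We use $\psi_\mu$ and $\psi_\nu$ only on a closed disk about $0$ on which $|\varphi_\mu|,|\varphi_\nu|\ge\frac12$.

The exceptional set in the next claim does not depend on $\chi$. This will let us apply it to functions built from $H$.

\begin{claim}\label{cl:erg}
Almost surely, for all $\chi\in\cA$,
\[
\lim_{L\to\infty}\frac1L\sum_{n=0}^{L-1}\exp\Big(i\re\sum_{k\ge-n}\widehat\chi(k)\frac{a_{n+k}}{a_n}\xi_{n+k}\Big)=\prod_{k\in\Z}\varphi_\mu(\widehat\chi(k)).
\]
\end{claim}

\begin{proof}
Extend $(\xi_n)$ to a two-sided independent sequence with the same law. In Case I let $b_k=(1+|k|)^{1/\alpha}$. In Case II let $(b_k)$ be any of the countably many sequences $e^{|k|/l}$, $l=1,2,\dots$. The stationary sequence $Y_n=\sup_k|\xi_{n+k}|/b_k$ is a.s.\ finite. By the ergodic theorem, a.s.\ the empirical distributions of $Y_n$ and of $(\xi_{n-M},\dots,\xi_{n+M})$ converge weakly to the corresponding laws, for all $(b_k)$ and all integers $M$. Fix such a realization.

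By \eqref{eq:weights}, $a_{n+k}/a_n\le C(1+|k|)^{|\gamma|}$, and this ratio tends to $1$ for fixed $k$. Given $\chi$, choose $(b_k)$ so that
\[
\delta_M=C\sum_{|k|>M}|\widehat\chi(k)|(1+|k|)^{|\gamma|}b_k
\]
is finite. The terms with $|k|>M$ contribute at most $\delta_MY_n$ to the inner sum in the claim. So every limit point of the averages is within $\E\min(2,\delta_MY_0)$ of $\prod_{|k|\le M}\varphi_\mu(\widehat\chi(k))$. Let $M\to\infty$.
\end{proof}

We return to the setting of Section \ref{sec:cont}. Choose $\chi_0\in\cA$, supported in $J$ and equal to $1$ on an open interval of angles $J_0$. If $J$ is the whole circle, take $\chi_0\equiv1$ and $J_0=(-\pi,\pi)$. By Claim \ref{cl:cont},
\[
H(e^{i\theta})=\rho e^{ih(\theta)},\qquad\theta\in J_0,
\]
where $h$ is real valued and real analytic. For $m\in\Z^p$ and small $x\in[0,\infty)^p$ put
\[
\Psi_\mu(m;x)=\int_{\T^p}\psi_\mu(x_1\omega_1+\dots+x_p\omega_p)\,\omega_1^{-m_1}\cdots\omega_p^{-m_p}\dd\omega .
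\]

\begin{claim}\label{cl:id}
There is $\delta>0$ such that, if $\sum x_j\le\delta$ and $\theta_1,\dots,\theta_p\in J_0$ satisfy $\sum m_j\theta_j\in2\pi\Z$, then
\begin{equation}\label{eq:id}
\Psi_\nu(m;x)=\exp\Big(i\sum_jm_jh(\theta_j)\Big)\,\Psi_\mu(m;\rho x).
\end{equation}
\end{claim}

\begin{proof}
Let $\chi\in\cA$ be supported in $J$. Then $\chi H$, extended by zero, belongs to $\cA$. Integrate the identity $g=Hf$ on $|z|=r$ against $\chi(\theta)e^{-in\theta}$, and let $r\uparrow1$. The Fourier coefficients of $\chi(\theta)H(re^{i\theta})$ decay faster than any power (exponentially in Case II), uniformly for $r$ near $1$. Dominated convergence therefore gives, for every $n\ge0$,
\[
\sum_{k\ge-n}\widehat\chi(k)a_{n+k}\eta_{n+k}=\sum_{k\ge-n}\widehat{\chi H}(k)a_{n+k}\xi_{n+k}.
\]
Dividing by $a_n$ and applying Claim \ref{cl:erg} to each side, we get
\begin{equation}\label{eq:prod}
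\prod_k\varphi_\nu(\widehat\chi(k))=\prod_k\varphi_\mu(\widehat{\chi H}(k)).
\end{equation}

We use this with $\chi=\chi_0P_L$, where $\omega\in\T^p$ and
\[
P_L(\theta)=\sum_{l=0}^{L-1}e^{-il\theta}\sum_jx_j\omega_je^{il\theta_j}.
\]
Let $b$ be either $\chi_0$ or $\chi_0H$. Put $\tau(d)=\sum_{|l|\ge d}|\widehat b(l)|$ and $d_k=\min(|k|,|k-L|)$. Writing $\widehat{bP_L}$ as a convolution, we find
\[
|\widehat{bP_L}(k)|\le\delta\tau(0),\qquad\Big|\widehat{bP_L}(k)-\one\{0\le k<L\}\sum_jx_j\omega_jb(\theta_j)e^{ik\theta_j}\Big|\le\delta\tau(d_k).
\]
Choose $\delta$ so small that, for both choices of $b$, the disk of radius $\delta\tau(0)$ lies in the disk where $|\varphi_\mu|,|\varphi_\nu|\ge\frac12$. There $\psi_\mu$ is uniformly continuous, and $|\psi_\mu(t)|\le2\E\min(2,|t\xi|)$. Moreover,
\[
\sum_{d\ge0}\E\min(2,\delta\tau(d)|\xi|)<\infty .
\]
In Case I this follows from $\E|\xi|^\alpha<\infty$. In Case II it follows from $\E\log^+|\xi|<\infty$, since $\tau$ decays exponentially. The same facts hold for $\nu$. Taking logarithms of absolute values in \eqref{eq:prod}, we conclude that
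\[
\sum_{k=0}^{L-1}\psi_\nu\Big(\sum_jx_j\omega_je^{ik\theta_j}\Big)=\sum_{k=0}^{L-1}\psi_\mu\Big(\sum_j\rho x_j\omega_je^{ih(\theta_j)}e^{ik\theta_j}\Big)+o(L),
\]
uniformly in $\omega$. Multiply by $\prod\omega_j^{-m_j}$ and integrate over $\T^p$. Since $\sum m_j\theta_j\in2\pi\Z$, every term on the left yields the left side of \eqref{eq:id}, and every term of the sum on the right yields its right side. Divide by $L$ and let $L\to\infty$.
\end{proof}

\begin{claim}\label{cl:mono}
If $\mu$ is not Gaussian, then $H(z)=\lambda z^k$ with $\lambda\ne0$ and $k\in\Z$.
\end{claim}

\begin{proof}
On $J_0$ we have $zH'/H=h'(\theta)$. If $h'$ is constant, then $zH'/H$ is constant throughout $\D$. Its value at the origin is the order $k$ of $H$ there, so $H=\lambda z^k$. We assume that $h'$ is not constant, and show that $\mu$ is Gaussian.

Fix $p\ge3$ such that $p$ times the length of $J_0$ exceeds $2\pi$. Let $m\in\Z^p$ have no zero entry. The image of $J_0^p$ under $\theta\mapsto\sum m_j\theta_j$ is an interval longer than $2\pi$. So some hyperplane $\sum m_j\theta_j=2\pi l$, $l\in\Z$, meets $J_0^p$. Suppose that $\Psi_\mu(m;\rho x)\ne0$ for some $x$ with $\sum x_j\le\delta$. By \eqref{eq:id}, $\sum m_jh(\theta_j)$ is constant on this convex intersection. Differentiating in the direction $(1/m_1,-1/m_2,0,\dots,0)$ gives $h'(\theta_1)=h'(\theta_2)$. As $m_3\ne0$, the pair $(\theta_1,\theta_2)$ ranges over a nonempty open set. Thus $h'$ is constant on an interval, and hence on $J_0$, a contradiction.

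It follows that, for all small $x$, every nonzero Fourier coefficient of the continuous function $\omega\mapsto\psi_\mu(\sum x_j\omega_j)$ has some index $m_j=0$. Its Fej\'er means are therefore sums of functions that each omit one of the variables. Such functions are annihilated by taking one difference in every variable. Consequently
\begin{equation}\label{eq:diff}
\sum_{\epsilon\in\{\pm\}^p}\epsilon_1\cdots\epsilon_p\,\psi_\mu(u_1^{\epsilon_1}+\dots+u_p^{\epsilon_p})=0
\end{equation}
for all sufficiently small complex numbers $u_j^\pm$ with $|u_j^+|=|u_j^-|$.

Take nonzero $d_1,\dots,d_p\in\C$ with $|\arg d_1|<\frac\pi8$ and $|\arg d_2-\frac\pi2|<\frac\pi8$. Every $w\in\C=\R^2$ can be written as $w_1+w_2$, with $w_j\perp d_j$ and $|w_j|\le2|w|$. Put $w_j=0$ for $j\ge3$, and use \eqref{eq:diff} with $u_j^\pm=w_j\pm sd_j$. For $w$ in a fixed disk about $0$ and all small $s>0$, we obtain
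\[
\sum_\epsilon\epsilon_1\cdots\epsilon_p\,\psi_\mu\Big(w+s\sum_j\epsilon_jd_j\Big)=0 .
\]
Dividing by $(2s)^p$ and letting $s\to0$ gives $\partial_{d_1}\cdots\partial_{d_p}\psi_\mu=0$ in that disk, in the sense of distributions. By multilinearity, all partial derivatives of order $p$ vanish. So $\psi_\mu$ is a polynomial in $\re w$ and $\im w$ near $0$.

Fix $t\in\C$, and let $\xi'$ be an independent copy of $\xi$. The characteristic function $s\mapsto|\varphi_\mu(st)|^2$ of $\re(t\xi)-\re(t\xi')$ agrees near $0$ with the exponential of a polynomial. We now use three classical facts \cite[Chapters 7, 8]{Lu}. A characteristic function that agrees near $0$ with an entire function agrees with it on $\R$. A characteristic function that is the exponential of a polynomial belongs to a normal law, possibly degenerate (Marcinkiewicz). Independent summands of a normal variable are normal (Cram\'er). Thus $\re(t\xi)$ is normal for every $t$, and $\mu$ is Gaussian.
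\end{proof}

\subsection{Gaussian coefficients}

\begin{claim}\label{cl:gauss}
Suppose that $\mu=\nu$ is Gaussian but not exceptional, and that $J$ is the whole circle. Then $H$ is constant.
\end{claim}

\begin{proof}
Since $\xi-\E\xi$ is not rotation invariant, $\sigma=\E(\xi-\E\xi)^2\ne0$. After a rotation of the law we may assume that $\sigma>0$. Then $X=\re\xi$ and $Y=\im\xi$ are independent, and $X$ is not constant. Also $Y$ is not a.s.\ zero, as $\mu$ is not exceptional.

Write $f=f_X+if_Y$ accordingly. If $f(w)=f(\bar w)=0$, then $f_X(w)=f_Y(w)=0$. But $f_Y$ has a.s.\ countably many zeros, and the independent function $f_X$ vanishes at any given point with probability $0$. So a.s.\ there is no $w\in\D$, real or not, with $f(w)=f(\bar w)=0$. We include this property in the definition of $\Omega_\mu$.

Now $\psi_\mu(t)=-\frac12\operatorname{Var}\re(t\xi)$, which gives $\Psi_\mu((1,1);x)=-\frac14\sigma x_1x_2$. Applying \eqref{eq:id} with $m=(1,1)$ and $\theta_2=-\theta_1$, we get $H(z)H(\bar z)=1$ on $\T$. Hence $\rho=1$ and $H(\bar z)=\overline{H(z)}$ on $\T$, and by analytic continuation in $\D$. The zeros and the poles of $H$ are thus symmetric about the real axis. They are zeros of $g$ and of $f$ respectively, so there are none. Since $|H|=1$ on $\T$, the function $H$ is constant.
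\end{proof}

For $a_n=1$ and standard complex Gaussian $\xi$, the next claim is contained in \cite{HS}. Our proof adapts an observation from \cite{PV}: in that case, conditioning $f$ to vanish at a point amounts to multiplying it by a Blaschke factor.

\begin{claim}\label{cl:exc}
If $\mu$ is exceptional, then $\cZ_f$ is not number rigid.
\end{claim}

\begin{proof}
Let $\FF=\C$ for the first type of exceptional law, and $\FF=\R$ for the second. After multiplication by a constant, $f=bA+f_0$. Here $b\in\FF$, $A(z)=\sum a_nz^n$, and $f_0$ is the standard Gaussian function of the Hilbert space $\cH$ over $\FF$ with orthonormal basis $e_n=a_nz^n$. For $w\in\D\cap\FF$ put
\[
B_w(z)=\frac{1-\bar w}{1-w}\cdot\frac{z-w}{1-\bar wz},\qquad\cH_w=\{h\in\cH:h(w)=0\}.
\]
We show that the law of $B_wf$ is equivalent to the law of $f$ given $f(w)=0$. The latter is the law of $bA+h_0+f_w$, where $h_0\in\cH$ is non-random, $h_0(w)=-bA(w)$, and $f_w$ is the standard Gaussian function of $\cH_w$.

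Multiplication by $z$ sends $e_n$ to $(a_n/a_{n+1})e_{n+1}$. By \eqref{eq:weights}, its powers grow at most polynomially in norm, and it differs from the shift $V:e_n\mapsto e_{n+1}$ by a Hilbert--Schmidt operator. By the resolvent identity, the operator $T$ of multiplication by $B_w$ differs from $B_w(V)$ by a Hilbert--Schmidt operator. Now $B_w(V)$ is an isometry whose range has codimension one. So $T^*T-I$ is Hilbert--Schmidt, and $T$ is Fredholm of index $-1$. Being injective, $T$ is an isomorphism of $\cH$ onto $\cH_w$. By the Feldman--H\'ajek theorem \cite[Chapter 6]{Bo}, these properties of $T$ imply that $B_wf_0$ and $f_w$ have equivalent laws.

It remains to compare the means. Since $B_w(1)=1$, the function $(B_w-1)A$ is a constant multiple of $(1-z)A/(1-\bar wz)$. It lies in $\cH$, because $(1-z)A\in\cH$ by \eqref{eq:weights}. So the difference of the means, $b(B_w-1)A-h_0$, belongs to $\cH_w$. The Cameron--Martin theorem gives the asserted equivalence.

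Let $K=\{|z-\frac12|\le\frac14\}$, and suppose that $\#(\cZ_f\cap K)=\Gamma(\cZ_f\setminus K)$ a.s. Let $\cN$ be the set of holomorphic functions for which this identity fails. For $w\in K\cap\FF$, multiplication by $B_w$ adds one zero in $K$ and none outside, so $B_wf\in\cN$ a.s. Therefore $\PP[f\in\cN\mid f(w)=0]=1$. Condition on $\xi_1,\xi_2,\dots$, and apply the area formula to the map that sends $w$ to the value of $\xi_0$ for which $f(w)=0$. This gives the Kac--Rice identity
\[
\E\big[\one_\cN(f)\,\#(\cZ_f\cap K\cap\FF)\big]=\int_{K\cap\FF}\E\big[\one_\cN(f)|f'(w)|^d\bigm|f(w)=0\big]\,p_w(0)\dd w,
\]
where $d=\dim_\R\FF$ and $p_w$ is the density of $f(w)$ on $\FF$. The left side is zero and the right side is positive, a contradiction.
\end{proof}

\subsection{Finishing the proofs}

The first assertion of Theorem \ref{thm:2} is Claim \ref{cl:mono} in Case I, since an open set meeting $\T$ contains a region of the form used in Section \ref{sec:cont}.

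Now take $\nu=\mu$, and let $U$ be an open set such that, for any two sequences in $\Omega_\mu$,
\begin{equation}\label{eq:inj}
\cZ_f\cap U=\cZ_g\cap U\quad\Longrightarrow\quad\cZ_f=\cZ_g .
\end{equation}
Let $\mathcal B$ be a Borel set of configurations. The images of $\Omega_\mu\cap\{\cZ_f\in\mathcal B\}$ and $\Omega_\mu\cap\{\cZ_f\notin\mathcal B\}$ under $(\xi_n)\mapsto\cZ_f\cap U$ are disjoint analytic sets. By Lusin's separation theorem, a Borel set separates them. Hence, on $\Omega_\mu$, the process $\cZ_f$ is measurable with respect to $\cZ_f\cap U$. That is, $\cZ_f$ is determined by $U$. This completes the proof of Theorem \ref{thm:2}.

For Theorem \ref{thm:1}, let $U=\D\setminus K$ with $K\subset\D$ compact, so that $J$ is the whole circle. Every law falls under Case I or Case II. Property \eqref{eq:inj} follows from Claim \ref{cl:mono} if $\mu$ is not Gaussian, and from Claim \ref{cl:gauss} if $\mu$ is Gaussian but not exceptional. The exceptional laws are covered by Claim \ref{cl:exc}.

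Finally, we prove Corollary \ref{cor}. If $g=\lambda z^kf$, then $(a_{n+k}/a_n)\eta_{n+k}=\lambda\xi_n$ for all large $n$. Claim \ref{cl:erg} then gives $\varphi_\nu(t)=\varphi_\mu(\lambda t)$ for all $t$, which is excluded. So, by Theorem \ref{thm:2}, the configurations in $U$ produced by $\Omega_\mu$ and by $\Omega_\nu$ form disjoint analytic sets. A Borel set separating them shows that the two laws are mutually singular.\hfill$\square$

\section{Examples}\label{sec:ex}

\subsection{The Littlewood and Steinhaus series}

Let $f(z)=\sum\pm z^n$, with independent fair signs. Comparing constant terms in Theorem \ref{thm:2} gives $k=0$ and $\lambda=\pm1$. So the zeros in any neighborhood of any point of $\T$ determine all the signs, up to a global change of sign.

If instead $\xi$ is uniform on $\T$, those zeros determine $f$ up to a unimodular factor. By \cite{LMS}, this zero set converges to the Peres--Vir\'ag process when it is recentered at points tending to $\T$. Nevertheless, by Corollary \ref{cor}, the two processes are mutually singular in every neighborhood of a boundary point.

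\subsection{The hyperbolic series}

For $\beta>0$, the weights
\[
a_n^2=\frac{\beta(\beta+1)\cdots(\beta+n-1)}{n!}
\]
satisfy \eqref{eq:weights} with $\gamma=(\beta-1)/2$, since $a_{n+1}/a_n=1+O(1/n)$. With standard complex Gaussian coefficients, they give the zero sets that are invariant under the automorphisms of the disk (see \cite{PV}). By Theorem \ref{thm:1}, none of these is number rigid.

This conclusion is unstable. Let $X,Y$ be independent standard real Gaussians. For $\xi=X+isY$, the zero set is not number rigid at $s=0$ and $s=1$, and it is fully rigid for all $0<s<1$. For $\xi=X+iY+\varepsilon\omega$, with $\omega$ independent and uniform on $\T$, the law has a smooth positive density and tends to the complex Gaussian law in total variation as $\varepsilon\to0$. By Cram\'er's theorem it is not Gaussian for any $\varepsilon>0$. So the zeros near a single boundary point determine all the others.

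\end{document}
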